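\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[pdfborder={0 0 0}]{hyperref}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Leb}{\mathcal{L}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ddr}{\,\mathrm{d}}
\newcommand{\dr}{\partial}
\newcommand{\hW}{\widehat{W}}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\curl}{curl}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[Hidden convexity in the cavitation problem]{Hidden convexity in the cavitation problem\\ of compressible elasticity}
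\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Ball's radial cavitating solution is the unique global energy minimizer among all deformations of a three-dimensional ball that open at most one cavity, of any shape and at any point. This holds at every supercritical load, for compressible neo-Hookean and Ogden materials of at least quadratic growth whose hydrostatic stress increases with volume. The radial critical load is the exact threshold for opening one cavity in a body of any shape. It is also the threshold for local minimality in a body with finitely many flaws. Finally, we show that John's twists of an incompressible annulus minimize the energy in their homotopy classes, and that large pure torsion of a clamped cylinder is not a minimizer.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this article is the variational problem
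\begin{equation}
\label{eq_informal}
\min_u \left\{ \int_\Omega W(\nabla u) \ddr x; \ u = \lambda x \text{ on } \dr \Omega, \ \Det \nabla u = (\det \nabla u) \Leb + V \delta_{x_0} \text{ for some } V \geqslant 0, \ x_0 \in \bar\Omega \right\}.
\end{equation}
Here $u : \Omega \subset \R^3 \to \R^3$ is the deformation of a compressible solid, $\lambda$ is the stretch imposed on its boundary, and $\Leb$ is the Lebesgue measure. The condition on the distributional Jacobian $\Det \nabla u$ allows a cavity of volume $V$ to open at $x_0$. The position, volume and shape of the cavity are all unknown.

Our model energies are the standard ones of the theory of cavitation. If $v_1,v_2,v_3$ are the singular values of $F$, they read
\begin{equation}
\label{eq_model}
W(F) = c_1 |F|^p + c_2 \sum_i v_i^\alpha + c_3 \sum_{i<k} (v_i v_k)^\beta + h(\det F), \qquad 2 \leqslant p, \alpha < 3, \quad 1 \leqslant \beta < \tfrac32,
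\end{equation}
with $c_1, c_2, c_3 \geqslant 0$, $c_1 + c_2 > 0$, $h \in C^2(0,\infty)$ and $h'(J) \to +\infty$ as $J \to \infty$. Finite sums of such terms are allowed as well. The energy of a pure dilation of volume ratio $J$ is $H(J) = W(J^{1/3} I)$, and $H'(J)$ is the corresponding hydrostatic stress. We require
\begin{equation}
\label{eq_pressure_volume}
H'' > 0, \qquad H'(1) = 0, \qquad H'(0+) = -\infty.
\end{equation}
The first condition says that the stress increases with the volume.

Our main result, Theorem \ref{theo_main}, gives the complete solution of \eqref{eq_informal} on a ball. \emph{There is a critical stretch $\lambda_c>1$ such that the unique global minimizer is $\lambda x$ if $\lambda \leqslant \lambda_c$, and Ball's radial cavitating solution if $\lambda > \lambda_c$.} The first half of this statement holds on every domain.

\subsection{Cavitation}

Rubber under triaxial tension ruptures by the sudden growth of internal holes \cite{GL}. Ball \cite{Ball} explained this by minimizing the energy among radial maps $u(x) = r(|x|) x/|x|$. Above a critical load the radial minimizer has $r(0) > 0$. The radial theory was developed further in \cite{Stuart, Siv86a, Siv86b}. An existence theory without symmetry was built by M\"uller and Spector \cite{MS}, and by Sivaloganathan and Spector \cite{SS00} for cavities at finitely many prescribed flaw points.

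Whether the radial solution remains a minimizer when nonradial competitors are allowed is a basic question left by Ball's work. It is stated as open in \cite{SS08a}, where necessary conditions are derived; see also \cite{Bevan}. For materials of slow growth the answer can be negative, because of filamentary voids \cite{JS}. The closest positive results that we know are the following.
\begin{itemize}
\item For \emph{incompressible} materials, Sivaloganathan and Spector \cite{SS08b} proved minimality among deformations whose cavity opens at the center of the ball.
\item They also treated spherical shells \cite{SS10a, SS10b}, including compressible ones, by a symmetrization that preserves the volume enclosed by the image of each sphere. This applies to polyconvex energies of sufficiently rapid growth. To our knowledge it has not been carried out for the compressible energies \eqref{eq_model}, whose growth is slow enough for cavities to open.
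\item For energies such as $|F|^p + h(\det F)$ with $2<p<3$, the papers \cite{MSS, BZ, BD} give sufficient conditions for $\lambda x$ to be a minimizer. They allow any number of cavities, but do not identify the critical load.
\end{itemize}

\subsection{Hidden convexity}

Ghoussoub, Kim, Lavenant and Palmer \cite{GKLP} showed that an equilibrium is a global minimizer when its pressure, seen in the deformed configuration, is semiconvex with a small enough constant. Their criterion cannot apply to a cavitating solution (Remark \ref{rk_pressure}). We look for convexity in other variables, namely the stretch $j$ of an area element and the volume ratio $J$.

The natural lower bound for $|F|^2$ in these variables is $J^2/j^2 + 2j$. It is nowhere convex, which is the obstacle to symmetrization. However, after subtracting its hydrostatic part $3J^{2/3}$, it becomes convex exactly on the region $j \geqslant J^{2/3}$, and this is the region visited by cavitating solutions. The same happens for every term of \eqref{eq_model}. The hydrostatic parts add up to $H$, which is convex by assumption.

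We combine this observation with two known ideas: the use of the isoperimetric inequality on spheres from \cite{SS08b, SS10a, SS10b}, and the field of rescaled radial solutions from \cite{Siv86b}. A further argument, which embeds the body in a very large ball, removes any assumption on the location of the cavity.

The restriction to one cavity is needed for uniqueness, since a Vitali packing of the ball by rescaled radial solutions has the same energy as the radial solution \cite{BM}. For finitely many flaws we determine the threshold of \emph{local} minimality. We do not settle whether, for the energies \eqref{eq_model}, several large interacting cavities can have less energy than a single one.

\bigskip

Section \ref{sec_setting} states the general assumptions and studies radial equilibria. Section \ref{sec_global} proves global optimality. In Section \ref{sec_examples} we check the assumptions for \eqref{eq_model}. There we also settle, by independent short arguments, the minimality question for two incompressible examples discussed in \cite{GKLP}: the twisted annulus and the twisted cylinder.

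\section{The variational problem and its radial equilibria}
\label{sec_setting}

\subsection{Notation and assumptions}

Throughout, $\Omega \subset \R^3$ is a bounded Lipschitz domain. We write $B_R(x_0)$ for an open ball, $B_R = B_R(0)$, and $|F|$ for the Frobenius norm. For $u$ locally in $H^1 \cap L^\infty$, the distributional Jacobian is
\begin{equation*}
\Det \nabla u = \nabla \cdot X_u, \qquad X_u = \tfrac13 (\cof \nabla u)^\top u \in L^1_{\rm loc}.
\end{equation*}

\begin{definition}
Let $Z \subset \bar\Omega$ be finite and $\lambda > 0$. We denote by $\A_\lambda(\Omega;Z)$ the set of $u \in H^1 \cap L^\infty(\Omega, \R^3)$ with trace $\lambda x$ such that $\det \nabla u$ is positive a.e.\ and integrable, and such that the extension of $u$ by $\lambda x$ satisfies
\begin{equation*}
\Det \nabla u = (\det \nabla u) \Leb + \sum_{z \in Z} V_z \delta_z \quad \text{in } \R^3, \qquad \text{for some } V_z \geqslant 0.
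\end{equation*}
The competitors in \eqref{eq_informal} form the set $\A_\lambda(\Omega) = \bigcup_{x_0 \in \bar\Omega} \A_\lambda(\Omega; \{x_0\})$. The energy is $E(u) = \int_\Omega W(\nabla u) \ddr x$, and $E(u;U)$ denotes the same integral over a set $U$.
\end{definition}

We impose no invertibility condition. Our results therefore remain true in any smaller class that contains the radial solution.

The stored energy is defined for $\det F > 0$ by $W(F) = \hW(v_1,v_2,v_3)$, where $\hW$ is symmetric and $C^2$ on $(0,\infty)^3$. We assume $W(F) \geqslant c|F|^2 - C$ with $c>0$, and normalize $W(I) = 0$. With $H(J) = W(J^{1/3}I)$, we define the \emph{reduced energy} on $(0,\infty)^2$ by
\begin{equation}
\label{eq_reduced}
\Psi(j,J) = \begin{cases} \hW \big( J/j, \sqrt{j}, \sqrt{j} \big) & \text{if } j \geqslant J^{2/3}, \\ H(J) & \text{if } j \leqslant J^{2/3}. \end{cases}
\end{equation}
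In Sections \ref{sec_setting} and \ref{sec_global} we make the following assumptions.
\begin{enumerate}
\item[(H1)] The Baker--Ericksen inequalities hold: $v_i \dr_i \hW > v_k \dr_k \hW$ whenever $v_i > v_k$.
\item[(H2)] The Hessian of $\Psi$ is positive definite on $\{ j > J^{2/3} \}$. Moreover $H'' > 0$ and $H'(1) = 0$.
\item[(H3)] For each $j$, $\Psi_J(j,J) \to -\infty$ as $J \to 0$.
\end{enumerate}
In particular $H \geqslant 0$.

\begin{lem}
\label{lem_reduced}
The function $\Psi$ is $C^1$, convex and nondecreasing in $j$. For every $F$ with $\det F>0$ and every unit vector $n$,
\begin{equation}
\label{eq_W_Psi}
W(F) \geqslant \Psi \big( |(\cof F) n|, \det F \big) \geqslant H(\det F).
\end{equation}
If the first inequality is an equality, then $F^\top F = a^2 n \otimes n + t^2 (I - n \otimes n)$ for some $0 < a \leqslant t$.
\end{lem}

\begin{proof}
For $j \geqslant J^{2/3}$, put $t = \sqrt j$ and $a = J/j \leqslant t$. Then
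\begin{equation}
\label{eq_derivatives}
j \Psi_j = t \dr_2 \hW - a \dr_1 \hW, \qquad j \Psi_J = \dr_1 \hW,
\end{equation}
where $\hW$ is evaluated at $(a,t,t)$. By (H1), $\Psi_j > 0$ when $j > J^{2/3}$. On the curve $j = J^{2/3}$ we have $\Psi_j = 0$ and $\Psi_J = H'$, so $\Psi$ is $C^1$. A segment meets this curve at most twice, and $\Psi$ is convex on each resulting piece by (H2). Hence $\Psi$ is convex.

Order the singular values as $v_1 \leqslant v_2 \leqslant v_3$ and let $t^2 = v_2 v_3$. By (H1), the function $s \mapsto \hW(v_1, t e^{-s}, t e^s)$ is strictly increasing on $[0,\infty)$. Thus $W(F) \geqslant \Psi(v_2 v_3, \det F)$, with equality only if $v_2 = v_3$. Since $v_2 v_3$ is the largest singular value of $\cof F$, we obtain \eqref{eq_W_Psi}. Suppose that equality holds and $v_1 < v_2$. The strict monotonicity of $\Psi$ gives $|(\cof F) n| = v_2 v_3$, so $n$ is an eigenvector of $F^\top F$ for the eigenvalue $v_1^2$. If $v_1=v_2=v_3$, the conclusion holds for every $n$.
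\end{proof}

\subsection{Radial equilibria}

Let $u(x) = r(R) x/R$ with $R = |x|$ and $0 < r' \leqslant r/R$. We set
\begin{equation*}
\theta = (r/R)^3, \qquad J = r' r^2/R^2, \qquad T = \Psi_J(\theta^{2/3}, J).
\end{equation*}
So $\theta$ is the volume enclosed by $u(\dr B_R)$ divided by $|B_R|$, $J \leqslant \theta$ is the Jacobian, and $T$ is the radial Cauchy stress. By \eqref{eq_derivatives}, the equilibrium equation $(R^2 \dr_1 \hW)' = 2R \dr_2 \hW$ becomes
\begin{equation}
\label{eq_ode}
R \theta' = 3 (J - \theta), \qquad R T' = 2 \theta^{-1/3} \Psi_j(\theta^{2/3}, J).
\end{equation}

We view \eqref{eq_ode} as a system for $(\theta,T)$ on the set $\{ T \leqslant H'(\theta) \}$. To justify this, differentiate $\Psi_j = 0$ and $\Psi_J = H'$ along the curve $j = J^{2/3}$. With second derivatives taken from the side $j \geqslant J^{2/3}$, we get $\Psi_{JJ} = H'' + \frac49 J^{-2/3} \Psi_{jj} > 0$ on the curve. So $\Psi_{JJ} > 0$ on all of $\{j \geqslant J^{2/3}\}$. By (H3), the equation $\Psi_J(\theta^{2/3},J) = T$ then has a unique solution $J \in (0,\theta]$, which is a $C^1$ function of $(\theta,T)$ up to the boundary. The boundary $\{T = H'(\theta)\}$ corresponds to $J = \theta$, and consists of rest points of \eqref{eq_ode}.

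\begin{definition}
A \emph{cavitating solution} is a solution of \eqref{eq_ode} on some interval $(0,R_0]$ such that $J < \theta$, $r(0+) > 0$ and $T(0+) = 0$.
\end{definition}

These are Ball's solutions: the last condition says that the cavity is free of traction. For the rest of Sections \ref{sec_setting} and \ref{sec_global} we assume that one exists, and we fix it. We denote it by $u_*$, with associated functions $\theta_*, J_*, T_*$. Existence is proved for the model energies in Proposition \ref{prop_model}.

\begin{lem}
\label{lem_field}
The cavitating solution extends to $R \in (0,\infty)$, and $\theta_*$ is a decreasing diffeomorphism onto $(\theta_c, \infty)$ for some $\theta_c > 1$. Define
\begin{equation*}
\bar J(\theta) = \begin{cases} \theta & \text{if } \theta \leqslant \theta_c, \\ J_*(\theta_*^{-1}(\theta)) & \text{if } \theta > \theta_c. \end{cases}
\end{equation*}
There is a function $G \in C^1(0,\infty)$ with the following properties.
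\begin{enumerate}
\item[(a)] $G = H$ on $(0,\theta_c]$, $0 \leqslant G < H$ on $(\theta_c,\infty)$, and $G(\theta)/\theta \to 0$ as $\theta \to \infty$.
\item[(b)] With $S(\theta) = \Psi_j(\theta^{2/3}, \bar J(\theta)) \geqslant 0$, we have for all $\theta, j, J > 0$
\begin{equation}
\label{eq_support}
\Psi(j,J) \geqslant G(\theta) + G'(\theta) (J - \theta) + S(\theta) (j - \theta^{2/3}).
\end{equation}
Equality implies $J = \bar J(\theta)$. It also implies $j = \theta^{2/3}$ if $\theta > \theta_c$, and $j \leqslant \theta^{2/3}$ if $\theta \leqslant \theta_c$.
\item[(c)] $E(u_*; B_R) = |B_R| \, G(\theta_*(R))$ for all $R > 0$.
\end{enumerate}
\end{lem}

\begin{proof}
While $J_* < \theta_*$, the function $\theta_*$ decreases and $T_*$ increases. Hence $0 < T_* < H'(\theta_*)$, which forces $\theta_* > 1$. For $R \geqslant R_0$ the trajectory therefore stays in a compact subset of $\{T \leqslant H'(\theta)\}$, and it cannot reach a rest point at finite $R$. So it is defined for all $R$, and it converges as $R \to \infty$. The limit is a rest point $(\theta_c, H'(\theta_c))$, and $\theta_c > 1$ because $H'(\theta_c) > 0$. As $R \to 0$ we have $\theta_* \to \infty$, since $r(0+) > 0$.

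Set $G = H$ on $(0,\theta_c]$, and define $G$ on $(\theta_c,\infty)$ by
\begin{equation}
\label{eq_def_G}
G(\theta_*) = \Psi(\theta_*^{2/3}, J_*) - T_* (J_* - \theta_*).
\end{equation}
By \eqref{eq_ode}, the derivative of the right-hand side with respect to $R$ is
\begin{equation*}
\tfrac23 \theta_*^{-1/3} \Psi_j \, \theta_*' - T_*' (J_* - \theta_*) + T_* \theta_*' = T_* \theta_*'.
\end{equation*}
Thus $G'(\theta_*) = T_*$. Letting $R \to \infty$ shows that $G$ is $C^1$ at $\theta_c$. On $(\theta_c,\infty)$ the derivative $G'$ is positive and decreases to $0$, whereas $H'$ increases. This proves (a).

The right-hand side of \eqref{eq_support} is the tangent plane of $\Psi$ at $(\theta^{2/3}, \bar J(\theta))$, so \eqref{eq_support} follows from convexity. If $\theta > \theta_c$, the Hessian is positive definite at that point, which is therefore the only contact point. If $\theta \leqslant \theta_c$, then $S(\theta)=0$ and equality means $\Psi(j,J) = H(J) = H(\theta) + H'(\theta)(J - \theta)$. This gives $J = \theta$ and $j \leqslant \theta^{2/3}$.

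Finally, \eqref{eq_ode} and \eqref{eq_def_G} give $\frac{\mathrm d}{\mathrm d R} \big[ |B_R| G(\theta_*) \big] = 4 \pi R^2 \, W(\nabla u_*)$. As $R \to 0$, the volume $|B_R| \theta_*$ stays bounded, so $|B_R| G(\theta_*) \to 0$ by (a). This proves (c).
\end{proof}

We call $\lambda_c = \theta_c^{1/3}$ the \emph{critical stretch}. For $\lambda > \lambda_c$ there is a unique $\ell > 0$ with $\theta_*(1/\ell) = \lambda^3$, and we set
\begin{equation*}
u_\lambda(x) = \ell \, u_*(x/\ell), \qquad x \in \R^3 \setminus \{0\}.
\end{equation*}
Then $u_\lambda = \lambda x$ on $\dr B_1$ and $|\nabla u_\lambda| \leqslant C/|x|$ in $B_1$. For a radial map we have $X_u = r^3 x/(3R^3)$. It follows that $u_\lambda \in \A_\lambda(B_1;\{0\})$, and we write $V_\lambda > 0$ for the volume of its cavity.

\begin{remark}
\label{rk_pressure}
For $W(F) = \frac12 |F|^2 + h(\det F)$, the pressure $\omega$ of \cite{GKLP} satisfies $\Delta u_\lambda = (\nabla \omega) \circ u_\lambda$ away from the origin. If $\omega$ had a semiconvex extension to $\R^3$, then $\Delta u_\lambda$ would be bounded. The singularity of the bounded map $u_\lambda$ would then be removable, which it is not.
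\end{remark}

\section{Global optimality}
\label{sec_global}

We use two classical facts. The first is Liouville's theorem in the form due to Reshetnyak \cite{Res}: an $H^1_{\rm loc}$ map on a connected open set whose gradient lies in $SO(3)$ a.e.\ is a rigid motion. The second is the isoperimetric inequality for Sobolev maps (compare \cite{Muller}), whose short proof we recall.

\begin{lem}
\label{lem_iso}
Let $\Sigma$ be a sphere with outer normal $n$, and let $u \in H^1 \cap L^\infty(\Sigma,\R^3)$. Then
\begin{equation*}
(36\pi)^{1/3} \left| \frac13 \int_\Sigma u \cdot (\cof \nabla u) n \right|^{2/3} \leqslant \int_\Sigma |(\cof \nabla u) n|.
\end{equation*}
Here $(\cof \nabla u) n$ is the cross product of the two tangential derivatives of $u$.
\end{lem}

\begin{proof}
Let $u$ be smooth, and let $d(y) \in \mathbb{Z}$ be the winding number of $u$ around $y$. The quantity between bars equals $\int d$, and the total variation of $d$ is at most the right-hand side. We conclude by $|d| \leqslant |d|^{3/2}$ and the sharp Sobolev inequality in $BV(\R^3)$. In general, we mollify. The approximations converge in $H^1$ and, along a subsequence, boundedly a.e., so both sides pass to the limit.
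\end{proof}

The next proposition compares an arbitrary deformation with the radial ones, sphere by sphere.

\begin{prop}
\label{prop_calibration}
Let $u \in H^1 \cap L^\infty(B_\rho(x_0), \R^3)$ have finite energy and positive integrable Jacobian. Assume that $\Det \nabla u = (\det \nabla u) \Leb + V \delta_{x_0}$ with $V \geqslant 0$. For $0 < R \leqslant \rho$ define
\begin{equation*}
\theta_u(R) = \frac{1}{|B_R|} \Big( V + \int_{B_R(x_0)} \det \nabla u \Big), \qquad
\D_u(R) = \int_{\dr B_R(x_0)} \Big( W(\nabla u) - G(\theta_u) - G'(\theta_u) (\det \nabla u - \theta_u) \Big).
\end{equation*}
Then $\D_u \geqslant 0$ a.e., and
\begin{equation}
\label{eq_calibration}
E(u; B_\rho(x_0)) = |B_\rho| \, G(\theta_u(\rho)) + \int_0^\rho \D_u(R) \ddr R.
\end{equation}
If $\D_u = 0$ a.e., then one of the following holds.
\begin{enumerate}
\item[(i)] $\theta_u$ is a constant $\theta \leqslant \theta_c$, $V = 0$, and $\nabla u^\top \nabla u = \theta^{2/3} I$ a.e.
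\item[(ii)] For some $\ell > 0$, we have $\theta_u(R) = \theta_*(R/\ell)$ and $(\nabla u^\top \nabla u)(x) = (\nabla u_*^\top \nabla u_*)((x - x_0)/\ell)$ a.e.
\end{enumerate}
\end{prop}

\begin{proof}
We may take $x_0 = 0$. Testing $\Det \nabla u = \nabla \cdot X_u$ against radial functions gives, for a.e.\ $R$,
\begin{equation}
\label{eq_flux}
|B_R| \, \theta_u(R) = \frac13 \int_{\dr B_R} u \cdot (\cof \nabla u) n.
\end{equation}
For a.e.\ $R$ the restriction of $u$ to $\dr B_R$ lies in $H^1\cap L^\infty$. By Lemma \ref{lem_iso}, the mean of $j = |(\cof \nabla u) n|$ over $\dr B_R$ is then at least $\theta_u^{2/3}$. Combining \eqref{eq_W_Psi} with \eqref{eq_support} at $\theta = \theta_u(R)$, we find
\begin{equation}
\label{eq_deficit}
\D_u(R) \geqslant S(\theta_u) \int_{\dr B_R} \big( j - \theta_u^{2/3} \big) \geqslant 0.
\end{equation}

The function $\theta_u$ is positive and locally absolutely continuous on $(0,\rho]$, with
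\begin{equation}
\label{eq_theta_prime}
|B_R| \, \theta_u' = \int_{\dr B_R} (\det \nabla u - \theta_u).
\end{equation}
Therefore
\begin{equation*}
\frac{\mathrm d}{\mathrm d R} \big[ |B_R| G(\theta_u) \big] = \int_{\dr B_R} W(\nabla u) - \D_u(R).
\end{equation*}
To obtain \eqref{eq_calibration}, it remains to see that $|B_R| G(\theta_u(R)) \to 0$ as $R \to 0$. If $V > 0$, then $\theta_u \to \infty$ and $|B_R| \theta_u \to V$, so this follows from Lemma \ref{lem_field}(a). If $V = 0$, then Jensen's inequality and \eqref{eq_W_Psi} give
\begin{equation*}
0 \leqslant |B_R| G(\theta_u) \leqslant |B_R| H(\theta_u) \leqslant E(u;B_R) \longrightarrow 0.
\end{equation*}

Suppose now that $\D_u = 0$ a.e. By \eqref{eq_deficit}, equality holds a.e.\ in \eqref{eq_support} and in the first inequality of \eqref{eq_W_Psi}. Lemmas \ref{lem_reduced} and \ref{lem_field}(b) then give, a.e.,
\begin{equation}
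\label{eq_metric}
\det \nabla u = \bar J(\theta_u), \qquad \nabla u^\top \nabla u = \frac{\bar J(\theta_u)^2}{\theta_u^{4/3}} \, n \otimes n + \theta_u^{2/3} (I - n \otimes n).
\end{equation}
When $\theta_u \leqslant \theta_c$, we used here that $j \leqslant \theta_u^{2/3}$ and $a \leqslant t$ together force $a = t$.

By \eqref{eq_theta_prime}, $\theta_u$ solves $R \theta_u' = 3 (\bar J(\theta_u) - \theta_u)$. The right-hand side is $C^1$ in $\theta_u$ on $(\theta_c,\infty)$, and the solutions $R \mapsto \theta_*(R/\ell)$ are global and never leave this interval. So if $\theta_u > \theta_c$ somewhere, then $\theta_u$ is one of these solutions. Otherwise $\theta_u$ is constant, and then $V = 0$. The two cases give (ii) and (i) by \eqref{eq_metric}.
\end{proof}

\begin{thm}
\label{theo_main}
Assume \textup{(H1)--(H3)} and that a cavitating solution exists. This is the case for all the energies \eqref{eq_model} satisfying \eqref{eq_pressure_volume}.
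\begin{enumerate}
\item[(a)] If $\lambda \leqslant \lambda_c$, then for every $\Omega$ the map $\lambda x$ is the unique minimizer of $E$ over $\A_\lambda(\Omega)$.
\item[(b)] If $\lambda > \lambda_c$, then $u_\lambda$ is the unique minimizer of $E$ over $\A_\lambda(B_1)$. The minimal energy is $|B_1| G(\lambda^3)$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $u$ be a competitor of finite energy, with cavitation point $x_0$.

(a) Extend $u$ by $\lambda x$, and take $\rho$ with $\bar\Omega \subset B_\rho(x_0)$. By \eqref{eq_flux}, $\theta_u(\rho) = \lambda^3 \leqslant \theta_c$. So \eqref{eq_calibration} reads
\begin{equation*}
E(u) - |\Omega| H(\lambda^3) = \int_0^\rho \D_u \ddr R \geqslant 0.
\end{equation*}
If equality holds, we are in case (i) of Proposition \ref{prop_calibration}. Then $u/\lambda$ is a rigid motion, and so $u = \lambda x$.

(b) The spheres centered at $x_0$ do not fit the boundary of $B_1$. We push this mismatch far away, where it costs almost nothing. For $L > 2$, let $\Theta_L$ be the value of $\theta$ for $u_\lambda$ at radius $L$, so that $\theta_c < \Theta_L < \lambda^3$. Define
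\begin{equation*}
u^L = \begin{cases} u & \text{in } B_1, \\ u_\lambda & \text{in } B_L \setminus B_1, \\ \Theta_L^{1/3} x & \text{outside } B_L, \end{cases}
\qquad\qquad
\tilde u = \begin{cases} u & \text{in } B_1, \\ u_\lambda & \text{outside } B_1. \end{cases}
\end{equation*}
The vector field $X_{u^L}$ differs from that of the extension of $u$ by $\lambda x$ by a continuous, piecewise $C^1$ radial field that vanishes in $B_1$. Hence $\Det \nabla u^L = (\det \nabla u^L) \Leb + V \delta_{x_0}$, and the same holds for $\tilde u$.

We apply Proposition \ref{prop_calibration} to $u^L$ on $B' = B_{L+2}(x_0)$. This ball contains $\bar B_L$, so $\theta_{u^L}(L+2) = \Theta_L$. On the other hand, Lemma \ref{lem_field}(c) and scaling give
\begin{equation*}
E(u^L; B') = E(u) - E(u_\lambda;B_1) + |B_L| \, G(\Theta_L) + |B' \setminus B_L| \, H(\Theta_L).
\end{equation*}
Comparing with \eqref{eq_calibration}, we obtain
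\begin{equation}
\label{eq_large_ball}
E(u) - E(u_\lambda;B_1) = \int_0^{L+2} \D_{u^L} \ddr R - |B' \setminus B_L| \, \big( H(\Theta_L) - G(\Theta_L) \big).
\end{equation}
To bound the last term, note that $\int_{B_L} \det \nabla u_\lambda = \Theta_L |B_L| - V_\lambda$. By \eqref{eq_W_Psi} and the convexity of $H$,
\begin{equation*}
|B_L| \, G(\Theta_L) \geqslant \int_{B_L} H(\det \nabla u_\lambda) \geqslant |B_L| \, H(\Theta_L) - H'(\Theta_L) V_\lambda.
\end{equation*}
Thus $0 \leqslant H(\Theta_L) - G(\Theta_L) \leqslant H'(\lambda^3) V_\lambda / |B_L|$. Since $|B' \setminus B_L| = O(L^2)$, the last term of \eqref{eq_large_ball} is $O(1/L)$. Moreover $\D_{u^L} \geqslant 0$, and $\D_{u^L}(R) = \D_{\tilde u}(R)$ for $R < L-1$. Letting $L \to \infty$, we conclude that
\begin{equation*}
E(u) - E(u_\lambda;B_1) \geqslant \int_0^\infty \D_{\tilde u} \ddr R \geqslant 0.
\end{equation*}

Suppose that $E(u) = E(u_\lambda;B_1)$. Then $\D_{\tilde u} = 0$ a.e., and \eqref{eq_metric} holds for $\tilde u$ on $\R^3$ with $n = (x-x_0)/|x-x_0|$. Outside $B_1$ we have $\tilde u = u_\lambda$, whose smallest principal stretch is simple and has direction $x/|x|$. Hence $x - x_0$ is parallel to $x$ for a.e.\ $|x|>1$, which forces $x_0 = 0$.

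Now $\theta_{\tilde u}(1) = \lambda^3 > \theta_c$. So we are in case (ii) of Proposition \ref{prop_calibration}, with the value of $\ell$ that defines $u_\lambda$. Therefore $\nabla \tilde u^\top \nabla \tilde u = \nabla u_\lambda^\top \nabla u_\lambda$ a.e. The map $\tilde u \circ u_\lambda^{-1}$ is defined on the exterior of the cavity of $u_\lambda$, which is connected, and its gradient lies in $SO(3)$. It is a rigid motion equal to the identity far away. Hence $u = u_\lambda$.
\end{proof}

The same stretch $\lambda_c$ governs the onset of cavitation in the model of \cite{SS00}, whatever the number and the position of the flaws.

\begin{cor}
\label{cor_flaws}
Under the assumptions of Theorem \ref{theo_main}, let $Z \subset \Omega$ be finite and nonempty. If $\lambda < \lambda_c$, then $\lambda x$ is a strict local minimizer of $E$ over $\A_\lambda(\Omega;Z)$ for the $L^\infty$ norm. If $\lambda > \lambda_c$, it is not a local minimizer.
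\end{cor}

\begin{proof}
Let $\lambda > \lambda_c$. Replacing $\lambda x$ by a rescaled and translated copy of $u_\lambda$ in a small ball centered at a point of $Z$ lowers the energy, because $G(\lambda^3) < H(\lambda^3)$. The new map is as close to $\lambda x$ in $L^\infty$ as we wish.

Let $\lambda < \lambda_c$, and suppose that $u_k \in \A_\lambda(\Omega;Z)$ converges to $\lambda x$ in $L^\infty$ with $E(u_k) \leqslant |\Omega| H(\lambda^3)$. We show that $u_k = \lambda x$ for large $k$. The sequence is bounded in $H^1$, so $\cof \nabla u_k$ is bounded in $L^1$ and converges to $\lambda^2 I$ in distributions. Together with the uniform convergence of $u_k$, this gives $X_{u_k} \to \lambda^3 x/3$ in distributions. The nonnegative measures $\Det \nabla u_k$ therefore converge weakly* to $\lambda^3 \Leb$.

Fix disjoint balls $B_\rho(z) \Subset \Omega$, $z \in Z$, and let $U$ be the rest of $\Omega$. For large $k$, all the ratios $\theta_z = \Det \nabla u_k(B_\rho(z))/|B_\rho|$ are smaller than $\theta_c$. The total mass of $\Det \nabla u_k$ in $\Omega$ is $\lambda^3 |\Omega|$. By Proposition \ref{prop_calibration}, \eqref{eq_W_Psi} and Jensen's inequality,
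\begin{equation*}
E(u_k) \geqslant \sum_{z \in Z} |B_\rho| H(\theta_z) + \int_U H(\det \nabla u_k) \geqslant |\Omega| H(\lambda^3).
\end{equation*}
So equality holds, and each ball falls under case (i) of Proposition \ref{prop_calibration}. Thus $u_k$ has no cavity, and Theorem \ref{theo_main}(a) gives $u_k = \lambda x$.
\end{proof}

\section{Examples}
\label{sec_examples}

\subsection{Neo-Hookean and Ogden materials}

We now prove the convexity announced in the introduction. An additive constant in $W$ plays no role.

\begin{prop}
\label{prop_model}
Every energy \eqref{eq_model} satisfying \eqref{eq_pressure_volume} fulfils the assumptions of Section \ref{sec_setting} and has a cavitating solution.
\end{prop}

\begin{proof}
The inequalities (H1) are immediate. The function $H - h$ is a nonnegative combination of concave powers of $J$, so $h$ is convex and $h' \leqslant H'$. Since $h'$ takes both signs, $h$ is bounded below, and $W$ is coercive.

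\emph{Convexity.} For $j > J^{2/3}$, write $t = \sqrt j$, $a = J/j$ and $s = t/a > 1$. We have $\Psi = H(J) + c_1 \psi_1 + c_2 \psi_2 + c_3 \psi_3$, where
\begin{gather*}
\psi_1 = (J^2 j^{-2} + 2j)^{p/2} - 3^{p/2} J^{p/3}, \qquad \psi_2 = J^\alpha j^{-\alpha} + 2 j^{\alpha/2} - 3 J^{\alpha/3}, \\
\psi_3 = j^\beta + 2 J^\beta j^{-\beta/2} - 3 J^{2\beta/3}.
\end{gather*}
Let $M_i$ be the symmetric matrix with entries $j^2 \dr_{jj} \psi_i$, $jJ \dr_{jJ} \psi_i$ and $J^2 \dr_{JJ} \psi_i$. It suffices to show that each $M_i$ is positive definite. Direct differentiation gives
\begin{align*}
M_2 &= \alpha a^\alpha \begin{pmatrix} \alpha + 1 + (\frac\alpha2 - 1) s^\alpha & -\alpha \\ -\alpha & \alpha - 1 + (1 - \frac\alpha3) s^{2\alpha/3} \end{pmatrix}, \\
M_3 &= \beta (at)^\beta \begin{pmatrix} \frac\beta2 + 1 + (\beta - 1) s^\beta & -\beta \\ -\beta & 2(\beta - 1) + 2(1 - \frac{2\beta}3) s^{\beta/3} \end{pmatrix}.
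\end{align*}
At $s = 1$ both are positive multiples of the positive semidefinite matrix $\left( \begin{smallmatrix} 3/2 & -1 \\ -1 & 2/3 \end{smallmatrix} \right)$. For the stated exponents, the first diagonal entry of each displayed array is nondecreasing in $s$, and the second is strictly increasing. So $M_2$ and $M_3$ are positive definite for $s > 1$.

For $\psi_1$, with $b = (s^2 - 1, 1)$, we find
\begin{equation*}
\frac{M_1}{p a^2 (a^2 + 2t^2)^{p/2-1}} = \begin{pmatrix} 3 & -2 \\ -2 & 1 + m \end{pmatrix} + \frac{p-2}{1 + 2s^2} \, b \otimes b, \qquad m = \Big(1 - \frac p3\Big) s^{2p/3} \Big( \frac{3}{1+2s^2} \Big)^{p/2-1}.
\end{equation*}
Since $1 + 2s^2 \leqslant 3s^2$, we have $m \geqslant (1 - \frac p3) s^{2 - p/3} > 1 - \frac p3$. If $m$ is replaced by $1 - \frac p3$, the determinant of the right-hand side becomes
\begin{equation*}
(p-2) \left[ \frac{(2 - \frac p3)(s^2-1)^2 + 4(s^2-1) + 3}{1 + 2s^2} - 1 \right] \geqslant 0.
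\end{equation*}
The first diagonal entry is positive, so $M_1$ is positive definite. This proves (H2).

\emph{Bounds on the stress.} For $j \geqslant J^{2/3}$,
\begin{equation*}
\Psi_J - h'(J) = c_1 p (a^2 + 2t^2)^{p/2-1} J j^{-2} + c_2 \alpha J^{\alpha-1} j^{-\alpha} + 2 c_3 \beta J^{\beta-1} j^{-\beta/2}.
\end{equation*}
Each term is nonnegative and at most its value at $j = J^{2/3}$; for the first one, use $a^2 + 2t^2 \leqslant 3j$. Hence
\begin{equation}
\label{eq_stress_bounds}
h'(J) \leqslant \Psi_J(j,J) \leqslant H'(J),
\end{equation}
and (H3) follows from \eqref{eq_pressure_volume}.

\emph{Existence.} By \eqref{eq_stress_bounds} there is $J_1$ such that $0 \leqslant T \leqslant 1$ implies $1 \leqslant J \leqslant J_1$. Take $\theta_1 \geqslant 2J_1$ with $H'(\theta_1) > 1$. On the strip $\theta \geqslant \theta_1$, $0 \leqslant T \leqslant 1$, the trajectories of \eqref{eq_ode} solve
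\begin{equation*}
\frac{\mathrm d T}{\mathrm d \theta} = - f(\theta,T), \qquad f = \frac{2 j \Psi_j}{3 \theta (\theta - J)}, \qquad j = \theta^{2/3}.
\end{equation*}
The contribution of $h$ to $j \Psi_j$ vanishes. So \eqref{eq_derivatives} gives $0 < f \leqslant C \theta^{q/3 - 2}$ with $q = \max(p,\alpha,2\beta) < 3$. This bound is integrable at infinity, and we increase $\theta_1$ so that its integral over $[\theta_1,\infty)$ is less than $1$.

For large $k$, solve the equation backwards on $[\theta_1,k]$ from $T(k) = 0$. These solutions stay in the strip. By the Arzel\`a--Ascoli theorem, a subsequence converges to a solution on $[\theta_1,\infty)$ with $T(\infty) = 0$.

Along this solution, solve $R \theta' = 3(J - \theta)$ on $(0,1]$ with $\theta(1) = \theta_1$. As $0 < J \leqslant \theta/2$, the solution exists on the whole interval and $\theta \geqslant \theta_1 R^{-3/2}$. In particular $T(0+) = 0$. Finally, $r = R \theta^{1/3}$ satisfies $R (\log r)' = J/\theta \leqslant C R^{3/2}$, so $r(0+) > 0$.
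\end{proof}

\begin{example}
For the compressible neo-Hookean energy
\begin{equation*}
W(F) = \frac\mu2 (|F|^2 - 3) - \mu \log \det F + \frac\kappa2 (\det F - 1)^2,
\end{equation*}
we have $H'' = \kappa + \mu (J^{-2} - \frac13 J^{-4/3}) \geqslant \kappa - \frac{4}{729} \mu$. Thus Theorem \ref{theo_main} applies as soon as $\kappa > 4\mu/729$, far below the values of $\kappa/\mu$ found in rubber.
\end{example}

\subsection{The twisted annulus}

John \cite{John} suggested that an annulus has infinitely many equilibria with identity boundary values. Post and Sivaloganathan \cite{PS} obtained them by minimizing in homotopy classes; see also \cite[Section 4.4]{GKLP}. It is natural to ask whether these minimizers are rotationally symmetric. Minimality of the symmetric twists was shown within restricted classes of twist maps in \cite{BK}, and for the weighted energy $\int |\nabla u|^2/|u|^2$ in \cite{MT}. We prove it for isotropic incompressible materials, by a length--area argument followed by a rearrangement.

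Let $A = \{ r_1 < |x| < r_2 \} \subset \mathbb{C}$ with $r_1>0$. An isotropic energy on planar matrices of determinant $1$ has the form $w(\gamma)$, where $\gamma = |v_2 - v_1|$ is the amount of shear. We assume that $w \in C^1[0,\infty)$ is strictly convex and superlinear, with $w'(0) = 0$. The neo-Hookean case is $w = \gamma^2/2$.

For $N \in \mathbb{Z}$, let $\mathcal{S}_N$ be the set of maps $u = x e^{\xi}$ such that:
\begin{itemize}
\item $\xi \in H^1(A,\mathbb{C})$ equals $0$ on the inner circle and $2\pi i N$ on the outer circle;
\item $\det \nabla u = 1$ a.e., and $u$ pushes the Lebesgue measure of $A$ forward to itself.
\end{itemize}
The symmetric twist is $u_N = x e^{i g(|x|)}$. Here $g$ is monotone, $g(r_1) = 0$ and $w'(R |g'(R)|) = c/R^2$, and $c \geqslant 0$ is determined by $g(r_2) = 2\pi N$.

\begin{prop}
For every $N$, the map $u_N$ is the unique minimizer of $\int_A w(\gamma)$ over $\mathcal{S}_N$.
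\end{prop}

\begin{proof}
Let $u \in \mathcal{S}_N$. We have $\gamma = 2 |\bar\dr u| = 2 |u| |\bar\dr \xi|$. As $1/x$ is holomorphic, Stokes' theorem gives $\int_A \bar\dr \xi / x = 2\pi^2 i N$. Hence
\begin{equation}
\label{eq_winding}
4 \pi^2 |N| \leqslant \int_A \frac{\gamma}{|u| |x|}.
\end{equation}
The conjugate $w^*(\sigma) = \sup_{\gamma \geqslant 0} (\sigma \gamma - w(\gamma))$ is convex and strictly increasing on $[0,\infty)$. By Young's inequality and the arithmetic--geometric mean inequality,
\begin{equation*}
\frac{c \gamma}{|u||x|} - w(\gamma) \leqslant w^* \Big( \frac{c}{|u||x|} \Big) \leqslant \frac12 w^* \Big( \frac{c}{|u|^2} \Big) + \frac12 w^* \Big( \frac{c}{|x|^2} \Big).
\end{equation*}
The last two terms have the same integral, because $u$ preserves the measure. So
\begin{equation*}
\int_A w(\gamma) \geqslant 4\pi^2 |N| c - \int_A w^* \big( c/|x|^2 \big).
\end{equation*}
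For $u_N$ we have $\gamma = R|g'|$, and every step is an equality.

Conversely, suppose that equality holds and $N \neq 0$. Then $|u| = |x|$ a.e., and $\det \nabla u = 1$ shows that $\xi = i \tilde g(|x|)$ for some real function $\tilde g$. Equality in Young's inequality gives $|\tilde g'| = |g'|$, and equality in \eqref{eq_winding} fixes the sign of $\tilde g'$. If $N = 0$, equality gives $\gamma = 0$. Then $\xi$ is holomorphic with zero trace, so it vanishes.
\end{proof}

\subsection{The twisted cylinder}

Let $\Omega = \{ |x_h| < 1 \} \times (0,1)$, with points written $(x_h,z)$. Let $u_a(x_h,z) = (R_{az} x_h, z)$, where $R_{az}$ is the rotation by the angle $az$. It is shown in \cite[Section 4.3]{GKLP} that, for small $a$, this map minimizes $E(u) = \frac12 \int_\Omega |\nabla u|^2$ among incompressible maps with the same boundary values. The case of large $a$ is left open there. Instability under torsion is classical when the lateral surface is free \cite{GS}. It persists when the whole boundary is clamped.

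\begin{prop}
For all large $a$, there are smooth volume-preserving diffeomorphisms of $\bar\Omega$, arbitrarily close to $u_a$ in $C^1$ and equal to it near $\dr\Omega$, whose energy is less than $E(u_a)$.
\end{prop}

\begin{proof}
Let $Y_\varepsilon$ be the flow of a divergence-free field $q \in C_c^\infty(\Omega,\R^3)$. Put $v = Y_\varepsilon \circ u_a$ and $\varphi = v - u_a$. We have $\Delta u_a = -a^2 ((u_a)_h, 0)$, and $\int |v_h|^2 = \int |(u_a)_h|^2$ because both maps preserve the volume. Therefore
\begin{align*}
E(v) - E(u_a) &= \frac12 \int_\Omega \big( |\nabla \varphi|^2 - a^2 |\varphi_h|^2 \big) \\
&= \frac{\varepsilon^2}{2} \int_\Omega \big( |\nabla_h q|^2 + |\dr_z q + a \dr_\vartheta q|^2 - a^2 |q_h|^2 \big) + O(\varepsilon^3),
\end{align*}
where $\dr_\vartheta = x_1 \dr_2 - x_2 \dr_1$ acts on Cartesian components.

Fix a nonzero axisymmetric function $\eta \in C_c^\infty(\Omega)$. Put $k = a/2$ and $e = (\cos kz, \sin kz, 0)$, and take
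\begin{equation*}
q = \curl (\eta e/k) = -\eta e + k^{-1} \nabla \eta \times e.
\end{equation*}
Since $\dr_\vartheta (\eta e) = 0$, the fields $\nabla_h q$, $a \dr_\vartheta q$ and $\dr_z q + \eta \dr_z e$ are bounded independently of $a \geqslant 1$. The last integral is thus $(k^2 - a^2) \int \eta^2 + O(a)$, which is negative for large $a$. For such an $a$, we conclude by taking $\varepsilon$ small.
\end{proof}

\end{document}
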